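\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,amscd,enumitem}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathbb M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\bB}{\mathbf B}
\newcommand{\bL}{\mathbf L}
\newcommand{\bW}{\mathbf W}
\newcommand{\Gimm}{\Omega^{\mathrm{imm}}}
\newcommand{\Gun}{\Omega^{\mathrm{unob}}}
\newcommand{\msh}{\mu\mathrm{sh}}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\DFuk}{DFuk}
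\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{prop}[Theo]{Proposition}
\newtheorem{lemma}[Theo]{Lemma}
\newtheorem{coro}[Theo]{Corollary}
\newtheorem{defi}[Theo]{Definition}
\theoremstyle{definition}
\newtheorem{rk}[Theo]{Remark}

\title[Lagrangian cobordism groups of cotangent bundles]{Lagrangian cobordism groups of cotangent bundles and algebraic $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the cobordism group of unobstructed exact immersed Lagrangians in the cotangent bundle of any closed manifold, where unobstructed means quantized by a sheaf. We compute it in terms of the Grothendieck group of the derived Fukaya category, the immersed cobordism group and the algebraic $K$-theory of the coefficient field. If local systems of all ranks are allowed, the Grothendieck class and the immersed class are complete invariants. In rank one they are not. For an oriented surface and complex coefficients, the kernel of the Biran--Cornea map is rationally the scissors congruence group $\mathcal P(\C)$. For a hyperbolic three-manifold, the volume obstructs its surjectivity.
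\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Immersed Lagrangians and cobordisms}

We fix a field $k$ and a closed connected manifold $N$ of dimension $n$.

An exact Lagrangian immersion in a cotangent bundle $T^*X$ lifts to a Legendrian in $J^1X=T^*X\times\R$, and a generic lift is embedded. We always work with these lifts. The last coordinate $t$ is the \emph{height}, and the image in $X\times\R$ is the \emph{front}. For a smooth function $a$ on $X$, we write $T_a$ for the map $(x,t)\mapsto(x,t+a(x))$ and for its lift to $J^1X$.

\begin{defi}
A \emph{brane} over a manifold $X$ is a Legendrian submanifold $\Lambda\subset J^1X$, proper over $X$, with a \emph{brane structure}: an object of the Kashiwara--Schapira stack $\msh_\Lambda$ whose microstalks have the form $k^r[d]$ with $0<r<\infty$.
\end{defi}

A brane structure is topological data. It amounts to a Maslov potential and a local system of rank $r$, twisted by relative Pin structures. We work in one of two settings. In \emph{rank one} we require $r=1$ for all branes and cobordisms. In \emph{arbitrary rank} we allow any $r$ on each component. A statement which names no setting holds in both.

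\begin{defi}
A \emph{cobordism} is a brane over $\R\times N$ whose Legendrian, on each of the regions $s\ll0$ and $s\gg0$, is a finite union of cylinders $T_{c_is}(\R\times\Lambda_i)$ with distinct constants $c_i$. Its \emph{ends} are the induced branes on the $\Lambda_i$. A \emph{concordance} is a cobordism with one end on each side, both with $c_i=0$.
\end{defi}

Its projection to $T^*\R\times T^*N=\C\times T^*N$ is an exact immersed Lagrangian cobordism in the sense of Biran and Cornea \cite{BC14}. The \emph{immersed cobordism group} $\Gimm(T^*N)$ is the abelian group generated by the branes over $N$, with one relation for each cobordism: the sum of the left ends equals the sum of the right ends. By the h-principle, its computation belongs to algebraic topology \cite{El84,Au87}.

\subsection{Unobstructed Lagrangians and cobordism groups}

We express unobstructedness with sheaves. Let $\tau$ be the coordinate dual to $t$, and identify $J^1X$ with the part $\{\tau<0\}$ of the cosphere bundle of $X\times\R$. Thus the sheaf $k_{\{t>f(x)\}}$ has singular support $j^1f$.

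\begin{defi}
An \emph{unobstructed brane} over $X$ is a locally bounded complex of sheaves $F$ on $X\times\R$ such that
\begin{enumerate}[label=(\roman*)]
\item its singular support at infinity is a Legendrian $\Lambda\subset J^1X$, proper over $X$,
\item its microlocalization is a brane structure on $\Lambda$,
\item it vanishes below the front.
\end{enumerate}
\end{defi}

An unobstructed cobordism has unobstructed ends, obtained by cutting the sheaf between the cylinders (Lemma \ref{lem:cut}). So there is an \emph{unobstructed cobordism group} $\Gun(T^*N)$, with a forgetful map to $\Gimm(T^*N)$.

Above the front, $F$ is pulled back from an object $F_+$ of the category $\Loc(X)$ of locally constant complexes with stalks in $\Perf=\Perf(k)$. The category $\Loc(N)$ is the derived Fukaya category of closed exact Lagrangians in $T^*N$ with local systems of finite rank (see \cite{Ab12}). The assignment $F\mapsto[F_+]$ is the Biran--Cornea map
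\[
\Theta:\Gun(T^*N)\longrightarrow K_0(\Loc N).
\]

\begin{rk}
The sheaf $F$ plays the role of a bounding cochain, or augmentation. Embedded exact Lagrangians and cobordisms are quantized in \cite{Gu23,AIL}. Sheaves are compared with augmentations in \cite{NRSSZ,RS} for $n\leqslant2$, and with sheaf-theoretic bounding cochains in \cite{IK}. We neither use nor prove a comparison with holomorphic curves.
\end{rk}

Biran and Cornea asked when maps such as $\Theta$ are isomorphisms \cite{BC14}. Haug proved that this is so for the two-torus \cite{Ha15}. Perrier \cite{Pe19} treated surfaces of higher genus by allowing unobstructed immersed cobordisms and using Abouzaid's computation of $K_0$ \cite{Ab08}. Rathel-Fournier corrected and completed his argument \cite{RF}. Bosshard treated Liouville surfaces \cite{Bo}, and Mu\~niz-Brea studied bielliptic surfaces \cite{MB}. For exact Lagrangians over $\Z/2$, an isomorphism is stated in \cite{BC21} for the group with embedded generators and marked immersed relations. Injectivity for closed Calabi--Yau manifolds is raised as an open question in \cite{SS}.

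We answer the question for the group $\Gun(T^*N)$ in every dimension. The main theorem classifies the unobstructed branes themselves. Let $\Perf^\simeq$ be the space of objects of $\Perf$, and let $K(k)$ be the algebraic $K$-theory space of $k$.

\begin{Theo}\label{thm:square}
There are a space $\bB$ and a loop space $\bL$, independent of $N$, such that $[N,\bB]$ is the set of concordance classes of unobstructed branes over $N$ and $[N,\bL]=\Gimm(T^*N)$. There is a loop map $\ind:\bL\to K(k)$ and a homotopy cartesian square
\[
\begin{CD}
\bB @>{\text{forget}}>> \bL\\
@V{F\mapsto F_+}VV @VV{\ind}V\\
\Perf^\simeq @>>> K(k).
\end{CD}
\]
\end{Theo}

So, up to concordance, an unobstructed Lagrangian consists of three things: an object of the Fukaya category, an immersed Lagrangian, and a homotopy between the two maps $N\to K(k)$ which they define. Put $K^{-i}(N)=\pi_i\Map(N,K(k))$ and $\Gimm_1(T^*N)=\pi_1\Map(N,\bL)$.

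\begin{Theo}\label{thm:group}
The group $\Gun(T^*N)$ is $\pi_0$ of the homotopy fibre product of $K(\Loc N)$ and $\Map(N,\bL)$ over $\Map(N,K(k))$. In particular there is an exact sequence
\begin{multline*}
K_1(\Loc N)\oplus\Gimm_1(T^*N)\longrightarrow K^{-1}(N)\longrightarrow\Gun(T^*N)\\
\longrightarrow K_0(\Loc N)\oplus\Gimm(T^*N)\longrightarrow K^0(N).
\end{multline*}
\end{Theo}

In arbitrary rank, this says that unobstructed cobordism has no rigidity beyond $K_0$ and the classical invariants.

\begin{coro}\label{cor:allranks}
In arbitrary rank, $\Theta$ is surjective and
\[
\Gun(T^*N)\;\cong\;K_0(\Loc N)\times_{K^0(N)}\Gimm(T^*N).
\]
\end{coro}

In rank one there are further invariants. Recall that the pre-Bloch group $\mathcal P(k)$ is generated by cross-ratios modulo the five-term relation. For $k=\C$ it governs scissors congruence in hyperbolic three-space \cite{Du01}. Its Dehn invariant is $[z]\mapsto z\wedge(1-z)$. Rationally, the kernel of the Dehn invariant is the Bloch group $\mathrm{Bl}(k)_\Q$ and its cokernel is $K_2(k)_\Q$.

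\begin{Theo}\label{thm:rankone}
In rank one, the following hold.
\begin{enumerate}[label=(\roman*)]
\item The map $\Theta$ is an isomorphism if $N=S^1$, and if $N$ is a surface and $k=\F_2$.
\item If $N$ is an oriented surface and $k$ is algebraically closed, then $\Theta$ is surjective and there is an exact sequence
\[
0\to\mathrm{Bl}(k)_\Q\to(\ker\Theta)_\Q\to\textstyle\bigwedge^2k^*_\Q\to K_2(k)_\Q\to0 .
\]
Hence $(\ker\Theta)_\Q\cong\mathcal P(k)_\Q$. The subgroup $\mathrm{Bl}(k)_\Q$ consists of the classes which also vanish in $\Gimm(T^*N)_\Q$.
\item If $N$ is orientable, $n\geqslant2$ and $k$ has characteristic zero, then $\Theta$ is not injective.
\item If $N$ is an oriented hyperbolic three-manifold and $k=\C$, then $\Theta$ is not surjective. It misses the class of any lift of the holonomy to $SL_2(\C)$.
\end{enumerate}
\end{Theo}

Hyperbolic volume is nonzero on $\mathrm{Bl}(\C)$. So the cotangent bundle of any oriented surface contains unobstructed Lagrangians which are isomorphic in the Fukaya category and immersed cobordant, but differ in $\Gun$.

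The Dehn invariant can also be seen on embedded Lagrangians in a closed manifold.

\begin{prop}\label{prop:torus}
Consider a cobordism group of the standard four-torus whose generators include the linear Lagrangian tori with rank one unitary local systems, and whose relations come from oriented immersed cobordisms with such local systems. Its map to $K_0(\DFuk(T^4))$ is not injective.
\end{prop}

\begin{rk}
Haug's group with local systems \cite{Ha15} has extra relations, coming from short exact sequences of local systems. We impose only relations which come from cobordisms. The isomorphism with $\mathcal P(k)_\Q$ in (ii) comes from comparing two exact sequences of vector spaces; we do not give explicit generators.
\end{rk}

\subsection{Relation with \cite{PR} and \cite{Ig02}}

Pan and Rutherford \cite{PR} classified Legendrians in $J^1S^1$ with Morse complex families up to cobordism, and realized all monodromy representations over surfaces. In our language, their results correspond to the case $N=S^1$ of Theorem \ref{thm:rankone} and to the surjectivity in (ii). They work with front diagrams. We use no classification of front singularities, which is why the dimension can be arbitrary.

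The model for Theorem \ref{thm:square} is a theorem of Igusa and Klein \cite{Ig02}, itself based on Waldhausen's work \cite{Wa85}. It identifies a space of acyclic based chain complexes over a ring $R$, with births, deaths and handle slides, as the fibre of a map $Q(BG_+)\to K(R)$. Eliashberg and Gromov brought such ideas to Legendrians through generating functions \cite{EG98}, and \'Alvarez-Gavela, Igusa and Sullivan use them to define higher torsion invariants \cite{AIS}. Our Legendrians need not have generating functions, and we obtain a complete classification. The map $\ind$ is close in spirit to Beilinson's microlocal $\varepsilon$-factors \cite{Be07} and to the index theorem of Dwyer, Weiss and Williams \cite{DWW}.

\subsection{Outline of the paper}

Near a point of the base, an unobstructed brane is filtered by height, and each step of the filtration is determined by its brane structure. The $S_\bullet$-construction forgets how the steps are glued. Hence unobstructed and immersed branes have the same $S_\bullet$-construction, and this gives $\ind$. We then show that attaching a fixed brane above or below is an invertible operation, and this gives the cartesian square.

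Section \ref{sec:imm} recalls the immersed group. Section \ref{sec:cones} relates cobordisms to iterated cones. Section \ref{sec:spaces} constructs $\bB$ and $\bL$ by scanning, in the style of Madsen and Weiss \cite{MW07}. Section \ref{sec:main} proves Theorems \ref{thm:square} and \ref{thm:group}, and Section \ref{sec:theta} proves the remaining statements.

Categories are $\infty$-categories, functors on sheaves are derived, and limits and colimits of spaces are homotopy limits and colimits.

\section{Computation of the immersed cobordism group}\label{sec:imm}

In this section we work in rank one. The material is classical.

We use the following description of brane structures \cite[Part 10]{Gu23}, \cite{Jin,NS}. The stack $\msh_\Lambda$ is locally constant. It is classified by the stable Gauss map $\Lambda\to U/O$ followed by a map
\[
U/O\longrightarrow B\mathrm{Pic}(k),\qquad \mathrm{Pic}(k)\simeq\Z\times Bk^* .
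\]
The latter is bijective on $\pi_1=\Z$ and sends the generator of $\pi_2(U/O)=\Z/2$ to $-1\in k^*$.

Let $G$ be its fibre. A brane structure is then a lift $g:\Lambda\to G$ of the Gauss map. The space $G$ is connected, with fundamental group $A=k^*/\{\pm1\}$. Let $\gamma$ be the virtual bundle on $G$ given by $U/O\to BO$, so that $g^*\gamma=T\Lambda-TX$. It is oriented, since the Maslov class vanishes on $G$. Let $\M$ be the Thom spectrum of $-\gamma$.

\begin{prop}[\cite{El84,Au87}]\label{prop:thom}
There is an isomorphism $\Gimm(T^*N)\cong\M^0(N)$.
\end{prop}

\begin{proof}
Bending the ends turns a cobordism into a concordance between disjoint unions, and conversely (see Proposition \ref{prop:presentation}). Generic Legendrian immersions are embedded. By the h-principle for Legendrian immersions, applied to branes and to concordances, we obtain the bordism group of closed $n$-manifolds $\Lambda$ with maps $\pi:\Lambda\to N$, $g:\Lambda\to G$ and a stable isomorphism $T\Lambda\cong\pi^*TN+g^*\gamma$. The Pontryagin--Thom construction identifies it with $\M^0(N)$.
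\end{proof}

An orientation of $N$ orients every brane. Pushing $[\Lambda]$ forward along $\Lambda\to G\to BA$ then gives a homomorphism
\begin{equation}\label{eq:h}
h:\Gimm(T^*N)\longrightarrow H_n(A;\Q)=\textstyle\bigwedge^nk^*_\Q .
\end{equation}
Taking $N=S^n$ defines $h$ on $\pi_n\M$.

\begin{lemma}\label{lem:thom}
We have $\pi_0\M=\Z$. Moreover:
\begin{enumerate}[label=(\roman*)]
\item $\pi_1\M\to H_1(G)=A$ is onto, and its kernel is no larger than $\{\pm1\}\subset k^*$.
\item $h:\pi_n\M\otimes\Q\to\bigwedge^nk^*_\Q$ is an isomorphism for $n\leqslant4$.
\item If $k=\F_2$, then $\pi_1\M=\pi_2\M=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Thom isomorphism gives $\pi_0$. The map in (i) is onto, with kernel generated by the Hopf class $\eta$. In characteristic two, $w_2(\gamma)$ is nonzero on $\pi_2G=\Z/2$, so $\eta$ vanishes. For (ii), the groups $\pi_iG$ are finite for $2\leqslant i\leqslant4$, so $\pi_n\M\otimes\Q=H_n(G;\Q)=H_n(A;\Q)$. For (iii), we have $G=SU/SO$. The fibre $SU$ of $G\to BSO$ is $2$-connected, so $\pi_i\M=\pi_iMSO$ for $i\leqslant2$.
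\end{proof}

\section{Lagrangian cobordisms and iterated cones}\label{sec:cones}

\subsection{Cutting and stacking}

Let $F$ be a sheaf on $X\times\R$ with singular support in $\{\tau\leqslant0\}$. By the microlocal cut-off lemma \cite[\S5.2]{KS90}, restriction is an isomorphism
\begin{equation}\label{eq:morse}
\Gamma(V\times(a,c);F)\xrightarrow{\ \sim\ }\Gamma(V\times(a,b);F)
\end{equation}
for $V\subset X$ open and $-\infty\leqslant a<b<c\leqslant\infty$.

Let $F$ be an unobstructed brane and $q:X\times\R\to X$ the projection. Vertical lines are non-characteristic, so \eqref{eq:morse} also holds on each of them. We get $q_*F=0$, and $q_!(F_{\{t\leqslant T\}})=0$ whenever $T$ is above the front. Hence $F_+=q_!F[1]$, and the unit
\begin{equation}\label{eq:unit}
F\longrightarrow q^!q_!F=q^*F_+
\end{equation}
is an isomorphism above the front. A generic vertical line crosses the front transversally, finitely many times. So the stalks of $F$ off the front, and those of $F_+$, lie in $\Perf$.

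We say that a brane $F'$ \emph{lies below} $F''$ if, over each point of $X$, all heights of $F'$ are smaller than all heights of $F''$. A tuple is \emph{stacked} if each member lies below all later ones.

\begin{lemma}\label{lem:hom}
If $F'$ and $F''$ are unobstructed and $F'$ lies below $F''$, then
\[
\Hom(F',F'')=0,\qquad \Hom(F'',F')\xrightarrow{\ \sim\ }\Hom(F''_+,F'_+)
\]
as complexes.
\end{lemma}

\begin{proof}
The cone of \eqref{eq:unit} for $F'$ has support disjoint from that of $F''$. Therefore
\[
\Hom(F',F'')=\Hom(F'_+,q_*F'')=0,\qquad \Hom(F'',F')=\Hom(q_!F'',q_!F').\qedhere
\]
\end{proof}

For a triangle $F'\to F\to F''$ with $F'$ below $F''$, the sheaf $F$ is an unobstructed brane on the union of the two Legendrians. We call it a \emph{stacked extension}. By Lemma \ref{lem:hom}, such extensions correspond to extensions of $F''_+$ by $F'_+$. For branes without a sheaf, a stacked extension is just the union.

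\begin{lemma}\label{lem:cut}
Let $F$ be an unobstructed brane whose front misses the graph of a smooth function $a$. Then $F$ is a stacked extension $F'\to F\to F''$, with the front of $F'$ below the graph and that of $F''$ above it. The space of such triangles is contractible.
\end{lemma}

\begin{proof}
After a vertical change of coordinates, $a=0$ and the front misses $\{|t|<1\}$. Let $E=F|_{t=0}$. By \eqref{eq:morse} we have $q_*(F|_{t>-1})=E$. So there is a map $q^*E\to F$ over $\{t>-1\}$, invertible over $\{|t|<1\}$. Glue $F|_{t<1}$ to $q^*E|_{t>-1}$ to obtain $F'\to F$, and let $F''$ be the cone. Uniqueness follows from the vanishing in Lemma \ref{lem:hom}.
\end{proof}

\begin{prop}\label{prop:presentation}
Each of the abelian groups $\Gun(T^*N)$ and $\Gimm(T^*N)$ is presented by the concordance classes of the corresponding branes, with a relation $[F]=[F']+[F'']$ for each stacked extension. In particular $\Theta$ is well defined.
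\end{prop}

\begin{proof}
For $|s|$ large, a cobordism is an iterated stacked extension of the translates $T_{c_is}F_i$ of its ends. By Lemma \ref{lem:hom}, the extension data are unaffected when we change these translations and keep the pieces stacked. So we can make the translations constant for $|s|$ larger still. The result is a concordance between iterated stacked extensions of translates of the ends. Since $T_aF$ is concordant to $F$, the relation given by the cobordism follows from those in the statement.

Conversely, take a stacked extension $F'\to F\to F''$. Let $\chi\geqslant0$ vanish for $s\ll0$ and equal $s$ for $s\gg0$. The same extension data glue $F'$ to $T_{\chi(s)}F''$ over $\R\times N$. This is a cobordism with left end $F$ and right ends $F'$, $F''$.
\end{proof}

\subsection{Finite branes}

We call a Legendrian $\Lambda$ \emph{finite} if the projection $\pi:\Lambda\to X$ has finite multiplicity everywhere: the algebras $C^\infty_p(\Lambda)/(\pi^*\mathfrak m_{\pi(p)})$ are finite-dimensional. The fibres of $\pi$ are then finite. An unobstructed brane on a finite Legendrian has all its stalks in $\Perf$, since by \eqref{eq:morse} each stalk equals the stalk just below it.

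Let $\Sh^c(Y)$ be the category of locally bounded complexes of sheaves on a manifold $Y$ with stalks in $\Perf$. Let $\cQ$ be the sheaf of stable categories associated with $Y\mapsto\Sh^c(Y)/\Loc(Y)$. It has pullbacks along all smooth maps. A section of $\cQ$ has a singular support at infinity and a microlocalization.

The functor which sends a complex to its constant germ at $z\in Y$ is fully faithful, and its right adjoint is the stalk. Hence
\begin{equation}\label{eq:stalkQ}
\cQ_z\simeq\{\text{germs $F$ of objects of $\Sh^c$ at $z$, with }F_z=0\}.
\end{equation}

The next lemma is well known in various forms; compare \cite[Part 10]{Gu23}.

\begin{lemma}\label{lem:Q}
If $\Lambda$ is finite, microlocalization identifies the brane structures on $\Lambda$ with the sections of $\cQ$ over $X\times\R$ which have singular support $\Lambda$ and microstalks of the permitted form.
\end{lemma}

\begin{proof}
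We compare stalks at $z=(x,c)$. Let $p_1,\dots,p_l$ be the points of $\Lambda$ over $z$, and let $F,F'$ be germs as in \eqref{eq:stalkQ} with singular support in $\Lambda$. There is a basis of neighbourhoods $O=V\times(c-\delta,c+\delta)$ of $z$, with $V$ a ball, for which $V\times(c-\delta,c-\delta/2)$ misses the front. By \eqref{eq:morse}, $\Gamma(O;F')=F'_z=0$ for these.

Consider the Sato triangle \cite[\S\S4.3--4.4]{KS90}
\[
\Delta^*\mathcal Hom(\mathrm{pr}_2^*F,\mathrm{pr}_1^*F')\longrightarrow\mathcal Hom(F,F')\longrightarrow\dot\pi_*\mu hom(F,F'),
\]
where $\Delta$ is the diagonal and $\dot\pi$ is the projection from the nonzero covectors. By \cite[Prop.~3.1.15]{KS90}, the stalk of the first term is a shift of $\colim_O\Hom(\Gamma_c(O;F),\Gamma(O;F'))=0$. The stalk of the third term is $\bigoplus_i\mu hom(F,F')_{p_i}$. By \cite[Thm.~6.1.2]{KS90}, microlocalization is fully faithful.

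Every object of $(\msh_\Lambda)_{p_i}$ is a simple object tensored with a complex. So it remains to find a simple germ at $z$ whose singular support is the germ $(\Lambda,p_i)$. In a chart, choose a compactly supported contact isotopy which carries a germ of the zero section to $(\Lambda,p_i)$. The fibre of $J^1X$ over $z$ has dimension $\dim X$, and $p_i$ is isolated in its intersection with $\Lambda$. So after a perturbation away from $p_i$, the image of the zero section meets this fibre only at $p_i$. The quantization of the isotopy \cite{GKS}, applied to $k_{\{t>0\}}$, gives the required germ.
\end{proof}

\subsection{General position}

A smooth map $f:Y\to X$ is \emph{adapted} to $\Lambda$ if it is transverse to $\Lambda\to X$ and the induced Legendrian immersion $Y\times_X\Lambda\to J^1Y$ is injective. Submersions are always adapted.

The pullback of an unobstructed brane along an adapted map is an unobstructed brane of the same rank \cite[Prop.~5.4.13, Cor.~7.5.13]{KS90}. Transverse pullback does not change the local algebras of $\Lambda\to X$, so it preserves finiteness. By Lemma \ref{lem:Q}, finite branes without a sheaf can be pulled back as well.

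A compactly supported contact isotopy of $J^1X$ transports branes, and its trace is a brane over $\R\times X$ to which every slice $\{s\}\times X$ is adapted. For unobstructed branes this is the theorem of \cite{GKS}. For brane structures it follows from the local constancy of $\msh_\Lambda$.

\begin{lemma}\label{lem:generic}
Let $\Lambda\subset J^1X$ be a Legendrian, proper over $X$, and let $Y\subset X$ be a properly embedded submanifold. Suppose that, outside a compact set of $X$, the Legendrian is finite and the inclusion of $Y$ is adapted. Then a $C^\infty$-small contact isotopy, compactly supported over any given neighbourhood of that set, makes both properties hold everywhere. Over a compact set, both properties are stable under $C^\infty$-small perturbations.
\end{lemma}

\begin{proof}
The local algebra at $p$ is the Jacobian algebra of a local generating function. Its finite-dimensionality is an open condition, whose failure has infinite codimension \cite{To72}. So finiteness is generic by jet transversality. A small diffeomorphism of $X$ makes $\Lambda\to X$ transverse to $Y$. The two branches at a double point of $Y\times_X\Lambda\to J^1Y$ come from distinct points of $\Lambda$, so they can be perturbed independently. Double points are then removed by general position, since $2\dim Y<\dim J^1Y$. Transversality and being an injective immersion are open conditions on compact sets.
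\end{proof}

\section{Classifying spaces of branes}\label{sec:spaces}

\subsection{Preliminaries}

Let $\cF$ be a sheaf of spaces on the site of smooth manifolds. Its \emph{shape} is $|\cF|=\colim_{[j]\in\Delta^{op}}\cF(\mathbb A^j)$, where $\mathbb A^j$ is the affine $j$-simplex. Two sections over $X$ are \emph{concordant} if they are the restrictions at $0$ and $1$ of a section over $\R\times X$. We identify a space $Z$ with the constant sheaf $\Map(-,Z)$. We need the following facts.

\begin{enumerate}[label=(S\arabic*)]
\item The set of concordance classes of sections of $\cF$ over $X$ is $[X,|\cF|]$ \cite[Thm.~1.1]{BBP}.
\item The shape is left adjoint to the constant sheaf functor \cite[\S1]{BBP}, so it preserves colimits. It also preserves finite products and fibre products over a constant sheaf, because $\Delta^{op}$ is sifted.
\item Equivalences of sheaves are detected on the stalks at the origins of the $\R^j$, and stalks commute with colimits \cite[\S7.2]{Lu09}.
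\item Let $\cE\to\cF$ be a map whose pullback along every section $X\to\cF$ is represented by an open subset of $X\times\R^p$ with nonempty convex fibres. Then $|\cE|\simeq|\cF|$.
\end{enumerate}
To see (S4), write $\cF$ as a colimit of manifolds. Each of the open subsets is homotopy equivalent to its base, so (S2) applies.

We write $\|U_\bullet\|$ for the realization of a simplicial space.

\subsection{Families}

Branes cannot be pulled back along arbitrary maps. We remedy this by adding variables.

\begin{defi}
A \emph{family} of branes over $X$, in $m$ variables, is the germ along $X\times\{0\}$ of a finite brane over $X\times\R^m$ to which all the slices $\{x\}\times\R^m$ are adapted.
\end{defi}

For any smooth map $f:X'\to X$, the map $f\times\mathrm{id}$ is adapted to such a brane, and the pullback is a family over $X'$. So families of unobstructed branes form a sheaf on the site of manifolds. By Lemma \ref{lem:Q}, so do families of branes. These sheaves are cut out by local conditions inside sheaves of germs of objects of $\Sh^c$ and $\cQ$. In particular their functoriality is inherited.

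Pulling back along $\R^{m+1}\to\R^m$ adds a variable. Let $\cB$ (unobstructed branes) and $\cL$ (branes) be the colimits of these sheaves over $m$, and put
\[
\bB=|\cB|,\qquad\bL=|\cL| .
\]
The map $F\mapsto F_+|_{X\times0}$ sends $\cB$ to the constant sheaf $\Perf^\simeq$. So it induces a map $\bB\to\Perf^\simeq$. We denote its fibre over $C$ by $\bB(C)$, and put $\bW=\bB(0)$. Note that $\bW$ is a union of components of $\bB$.

\begin{prop}\label{prop:represent}
The set $[N,\bB]$ is the set of concordance classes of unobstructed branes over $N$. Likewise, $[N,\bL]$ is the set of concordance classes of branes over $N$.
\end{prop}

\begin{proof}
The proof is the same in both cases. By (S1), (S2) and compactness of $N$, the homotopy classes are the concordance classes of families over $N$, up to adding variables. By Lemma \ref{lem:generic}, we may assume that all branes over $N$ and all their concordances are finite.

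Call a family \emph{regular} if $N\times\{0\}$ is adapted to it. A regular family restricts to a brane over $N$. By Lemma \ref{lem:generic}, a small contact isotopy makes any family regular, and its trace is a concordance of families. A concordance between regular families can be made constant near its ends. By the same lemma it can then be made regular, without changing the ends. So restriction defines a map from concordance classes of families to concordance classes of branes.

Embed $N$ in $\R^l$, with tubular retraction $\varrho$. For a finite brane $b$ over $N$, let $\mathrm{sc}(b)$ be its pullback along $(x,w)\mapsto\varrho(x+w)$. This map is a submersion on each slice. So $\mathrm{sc}(b)$ is a family; it is regular and restricts to $b$. This proves surjectivity. Using $(s,x,u,w)\mapsto(s+u,\varrho(x+w))$, we see that $\mathrm{sc}$ preserves concordance.

Finally, let $c$ be a regular family in $m$ variables which restricts to $b$. Consider
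\[
\R\times N\times\R^m\times\R^l\longrightarrow N\times\R^m,\qquad(s,x,v,w)\longmapsto\big(\varrho(x+sw),(1-s)v\big),
\]
near $v=w=0$. On the slice given by $(s,x)$, this map is a submersion if $s\neq0,1$. It is a submersion onto $\{x\}\times\R^m$ if $s=0$, and onto $N\times\{0\}$ if $s=1$. In each case it is adapted to $c$. So the pullback of $c$ is a concordance of families from $c$ to $\mathrm{sc}(b)$, formed in the last $l$ variables. This proves injectivity.
\end{proof}

\subsection{Stacked families}

The \emph{heights} of a family at $x$ are its finitely many heights over $(x,0)$. We use them to define stacked tuples of families. By properness, being stacked is an open condition. Let $\cB^{(p)}\subset\cB^p$ and $\cL^{(p)}\subset\cL^p$ be the subsheaves of stacked tuples.

\begin{lemma}\label{lem:stacked}
The maps $|\cB^{(p)}|\to\bB^p$ and $|\cL^{(p)}|\to\bL^p$ are equivalences.
\end{lemma}

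\begin{proof}
Let $\cE$ be the sheaf of tuples of families $b_i$ and smooth functions $a_i$ on $X$ such that $(T_{a_1}b_1,\dots,T_{a_p}b_p)$ is stacked. By (S4), forgetting the functions gives $|\cE|\simeq\bB^p$. On the other hand $\cE\cong\cB^{(p)}\times\R^p$, and $\cB^{(p)}$ is the subsheaf $a_1=\dots=a_p=0$. The argument for $\cL$ is identical.
\end{proof}

For a stable category $\mathcal C$, let $S_p\mathcal C$ be the space of chains $0=F_0\to F_1\to\dots\to F_p$, with their subquotients. This is Waldhausen's construction \cite{Wa85}, and $K(\mathcal C)=\Omega\|S_\bullet\mathcal C\|$. We abbreviate $S_p=S_p\Perf$.

Apply the construction to germs of objects of $\Sh^c$. Let $\cB_p$ be the sheaf of those chains whose successive quotients form a stacked tuple of unobstructed families. All subquotients of such a chain are families, so the condition is preserved by faces and degeneracies. We obtain a simplicial sheaf $\cB_\bullet$ with $\cB_0=*$ and $\cB_1=\cB$. Using $\cQ$ in place of $\Sh^c$ gives $\cL_\bullet$. There are simplicial maps
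\[
S_\bullet\longleftarrow\cB_\bullet\longrightarrow\cL_\bullet .
\]

Sections of $\cQ$ with disjoint fronts have no morphisms between them, so $\cL_p\simeq\cL^{(p)}$. Lemma \ref{lem:hom} and induction on $p$ give $\cB_p\simeq\cB^{(p)}\times_{S_1^p}S_p$. Put $\bB_p=|\cB_p|$ and $\bL_p=|\cL_p|$. By (S2) and Lemma \ref{lem:stacked},
\begin{equation}\label{eq:segal}
\bL_p\simeq\bL^p,\qquad\bB_p\simeq\bB^p\times_{S_1^p}S_p .
\end{equation}

So $\bL$ is a monoid. Moreover each triangle $C'\to C\to C''$ in $\Perf$ defines a product
\begin{equation}\label{eq:product}
\bB(C')\times\bB(C'')\longrightarrow\bB(C),\qquad(x,y)\longmapsto x\cdot y ,
\end{equation}
and each chain $C_1\to C_2\to C_3$ gives an associativity homotopy. In particular $\bW$ is a monoid, which acts on each $\bB(C)$ on both sides.

\begin{lemma}\label{lem:slide}
The two products $\bB(C')\times\bB(C'')\to\bB(C'\oplus C'')$, given by the two split triangles, are homotopic. The concordance class of a stacked direct sum of two branes over $N$, unobstructed or not, does not depend on their order.
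\end{lemma}

\begin{proof}
The linear maps $(v_1,\dots,v_{m+1})\mapsto((1-s)v_i+sv_{i+1})_{i\leqslant m}$ are surjective, and compatible as $m$ varies. Pulling back along them, we may naturally replace every family by one which does not depend on $v_1$.

By (S4), we may equip a pair of families $(b',b'')$ with a function $a$ such that $T_{-a}b'$ lies below $b''$ and $T_ab'$ lies above it. Consider
\[
T_{sa+(1-s^2)v_1}\,b'\;\oplus\;b'' .
\]
For $s\neq\pm1$, the two Legendrians are disjoint on each slice, because their coordinates dual to $v_1$ differ. For $s=\pm1$ they are disjoint because their heights differ. So this is a family over $\R\times X$. It is natural in $(b',b'',a)$ and joins the two stacked sums, and its local system at infinity is constantly $b'_+\oplus b''_+$. With Proposition \ref{prop:represent}, this proves both claims.
\end{proof}

\begin{lemma}\label{lem:grouplike}
The monoids $\pi_0\bL$ and $\pi_0\bW$ are groups, and each $\bB(C)$ is nonempty.
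\end{lemma}

\begin{proof}
We use Proposition \ref{prop:represent} with $N$ a point. Let $V=k^r[d]$ be a permitted microstalk. The cusp
\[
V\otimes k_{\{s>0,\ -s^{3/2}<t\leqslant s^{3/2}\}}
\]
shows that $V\otimes k_{(a,b]}$ is concordant to zero. So in $\pi_0\bL$ the point labelled $V$ is inverse to the point labelled $V[1]$. Such points generate this commutative monoid, which is therefore a group.

Now let $F$ be an unobstructed brane over a point with $F_+=0$. It is a finite sum of shifted interval sheaves $k_{(a,b]}$. There is a natural map $T_sF\to F$ for $s>0$, and its cone is an unobstructed brane over the half-line of parameters $s$. For large $s$ the map vanishes, so the cone is the stacked sum $F\oplus T_sF[1]$. For small $s$ it is the stacked sum, over the heights $c$ of $F$, of the sheaves $V_c\otimes k_{(c,c+s]}$, where $V_c$ is the microstalk. These are concordant to zero. So $F[1]$ is inverse to $F$.

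Lastly, $\bigoplus_ik_{(i,\infty)}[d_i]$ gives a point of $\bB(\bigoplus_ik[d_i])$.
\end{proof}

Hence $\bL\simeq\Omega\|\bL_\bullet\|$ \cite{Se74}. The group $[N,\bL]$ is abelian by Lemma \ref{lem:slide}. It equals $\Gimm(T^*N)$ by Propositions \ref{prop:presentation} and \ref{prop:represent}.

\section{Computation of the unobstructed Lagrangian cobordism group}\label{sec:main}

\subsection{The index map}

\begin{prop}\label{prop:devissage}
The forgetful map $\|\bB_\bullet\|\to\|\bL_\bullet\|$ is an equivalence.
\end{prop}

\begin{proof}
By (S2), it suffices to show that $\colim\cB_\bullet\to\colim\cL_\bullet$ is an equivalence of sheaves. By (S3), we can check this on the stalk at $0\in\R^j$. Let $Y_\bullet$ be the stalk of either $\cB_\bullet$ or $\cL_\bullet$. Let $Y^{\leqslant r}_\bullet$ consist of the chains whose last term has at most $r$ distinct heights at the origin. This is an exhaustive filtration by simplicial subspaces, each of which is levelwise a union of components.

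\emph{First step: the map $\|Y^{\leqslant r-1}_\bullet\|\to\|Y^{\leqslant r}_\bullet\|$ is an equivalence for $r\geqslant2$.} Let $Z_r$ be the space of germs of families with exactly $r$ heights. A chain of length $p$ with last term in $Z_r$ distributes the $r$ heights, in order, among its $p$ quotients. This distribution is a monotone map $[p]\to[r]$ with $0\mapsto0$ and $p\mapsto r$. Given the last term and this map, the space of chains is contractible. For $\cB$ this is Lemma \ref{lem:cut}. For $\cL$ it holds because the germ is the direct sum of its parts at each height.

In particular, the identity of $[r]$ gives a map $Z_r\times\Delta^r\to Y_\bullet^{\leqslant r}$. Let $H\subset\Delta^r$ be the union of the faces opposite to the vertices $0$ and $r$. The simplices of $\Delta^r$ outside $H$ are exactly the monotone maps above. So the square
\[
\begin{CD}
Z_r\times H @>>> Y^{\leqslant r-1}_\bullet\\
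@VVV @VVV\\
Z_r\times\Delta^r @>>> Y^{\leqslant r}_\bullet
\end{CD}
\]
is a pushout in each degree. For $r\geqslant2$, the two faces meet in a nonempty simplex, so $H$ is contractible. The claim follows.

\emph{Second step: the two simplicial spaces $Y^{\leqslant1}_\bullet$ agree.} We must show that the two spaces $Z_1$ agree. Fix a germ of finite Legendrian $\Lambda$ with the single height $c$ at the origin, and put $z=(0,c)$. For any $\delta>0$, the front over a small ball $V$ lies in $V\times(c-\delta/2,c+\delta/2)$.

By Lemma \ref{lem:Q} and \eqref{eq:stalkQ}, a germ of brane structure on $\Lambda$ is a germ of sheaf $F$ at $z$ with singular support $\Lambda$, permitted microstalks and $F_z=0$. Represent it on a box $V\times(c-\delta,c+\delta)$ as above. By \eqref{eq:morse}, it vanishes on the bottom part of the box. It is constant on the top part. So it extends to an unobstructed brane over $V$, by zero downwards and as a constant sheaf upwards. This extension functor is inverse to restriction.
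\end{proof}

\begin{defi}
The \emph{index map} is the loop map
\[
\ind:\bL\simeq\Omega\|\bL_\bullet\|\simeq\Omega\|\bB_\bullet\|\longrightarrow\Omega\|S_\bullet\|=K(k).
\]
\end{defi}

The square of Theorem \ref{thm:square} is thereby identified with the commutative square formed by $\bB_1\to\Omega\|\bB_\bullet\|$ and $S_1\to\Omega\|S_\bullet\|$.

\subsection{Attaching a brane is invertible}

\begin{prop}\label{prop:invertible}
For every triangle $C'\to C\to C''$, the product \eqref{eq:product} is an equivalence in each variable when the other one is fixed.
\end{prop}

\begin{proof}
Choose any $u\in\bB(C')$ and $u^+\in\bB(C'[1])$. The triangle and its rotation $C\to C''\to C'[1]$ give maps
\[
\lambda:\bB(C'')\to\bB(C),\ \ x\mapsto u\cdot x,\qquad\quad\rho:\bB(C)\to\bB(C''),\ \ y\mapsto y\cdot u^+ .
\]
Every triangle is the rotation of another one, and all fibres of $\bB$ are nonempty. So it suffices to show that $\rho\lambda$ and $\lambda\rho$ are equivalences.

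The triangle is a pushout square, whose two sides are the chains $C'\to C\to C''$ and $C'\to0\to C''$. They have the same composite, and the square splits its cone as $C''\oplus C'[1]$. Modulo $C'$, the two chains become the two split triangles of this sum. We apply associativity for the first chain, then Lemma \ref{lem:slide}, then associativity for the second chain:
\[
\rho\lambda(x)=(u\cdot x)\cdot u^+\simeq u\cdot(x\cdot u^+)\simeq u\cdot(u^+\cdot x)\simeq(u\cdot u^+)\cdot x .
\]
These are homotopies of maps in the variable $x$. In the last term, $u\cdot u^+$ belongs to $\bW$. It acts invertibly by Lemma \ref{lem:grouplike}.

For the other composite, let $D=C\times_{C''}C$, and map it to $C$ by the first projection. We have $D=C'\oplus C_\Delta$, where $C'$ is the fibre of the second projection and $C_\Delta$ is the diagonal copy of $C$. The chain $C'\to D\to C$ has successive quotients $C'$, $C$, $C'[1]$, and modulo $C'$ it becomes $C\to C''$. We apply associativity for this chain, then Lemma \ref{lem:slide} for $D$, then associativity for $C_\Delta\to D\to C$:
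\[
\lambda\rho(y)=u\cdot(y\cdot u^+)\simeq(u\cdot y)\cdot u^+\simeq(y\cdot u)\cdot u^+\simeq y\cdot(u\cdot u^+).
\]
The map $C_\Delta\to C$ is an equivalence. So the last factor again belongs to $\bW$, and acts invertibly.
\end{proof}

\subsection{Proof of Theorem \ref{thm:square}}

We need a variant of Quillen's Theorem B.

\begin{lemma}\label{lem:fibration}
Let $U_\bullet\to R_\bullet$ be a map of simplicial spaces with $U_0=R_0=*$. Assume that
\begin{enumerate}[label=(\alph*)]
\item $U_p\to U_1^p\times_{R_1^p}R_p$ is an equivalence for all $p$,
\item the fibres of $U_1\to R_1$ are nonempty,
\item for each point of $R_2$, the resulting product of fibres is an equivalence in each variable.
\end{enumerate}
Then $U_1\to R_1\times_{\Omega\|R_\bullet\|}\Omega\|U_\bullet\|$ is an equivalence.
\end{lemma}

\begin{proof}
For a simplex $\sigma:\Delta^p\to R_\bullet$, let $U^\sigma=U_\bullet\times_{R_\bullet}\Delta^p$. By (a), this is a Segal space with objects $0,\dots,p$. For $i\leqslant j$, its space of morphisms $U^\sigma(i,j)$ is the fibre of $U_1$ over the edge $\sigma_{ij}$.

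By (c), every morphism acts invertibly on the functor $U^\sigma(0,-)$. The category of arrows out of $0$ has contractible realization. By \cite[Prop.~1.6]{Se74}, it follows that $U^\sigma(0,j)$ is the space of paths from $0$ to $j$ in $\|U^\sigma\|$.

By (b), there is a morphism $0\to j$ for each $j$, so $\|U^\sigma\|$ is connected. By (c), precomposition with this morphism identifies $U^\sigma(j,j)$ with $U^\sigma(0,j)$. Hence $U^\sigma(j,j)$ is the loop space of $\|U^\sigma\|$ at $j$. Applying this to $\sigma$ and to its vertex $\sigma_j$, we see that $\|U^{\sigma_j}\|\to\|U^\sigma\|$ is an equivalence. So the functor $\sigma\mapsto\|U^\sigma\|$ sends every map of simplices to an equivalence.

Now $\|R_\bullet\|=\colim_\sigma\|\Delta^p\|$ and $\|U_\bullet\|=\colim_\sigma\|U^\sigma\|$. By descent \cite[Thm.~6.1.3.9]{Lu09}, we get
\[
\|U^\sigma\|\simeq\|U_\bullet\|\times_{\|R_\bullet\|}\|\Delta^p\| .
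\]
Take $p=1$. The fibre of $\Omega\|U_\bullet\|\to\Omega\|R_\bullet\|$ over the loop $\sigma$ is then the space of paths from $0$ to $1$ in $\|U^\sigma\|$. This is $U^\sigma(0,1)$, the fibre of $U_1$ over $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:square}]
We identified $[N,\bB]$ and $[N,\bL]$ in Section \ref{sec:spaces}. The map $\bB_\bullet\to S_\bullet$ satisfies (a) by \eqref{eq:segal}, (b) by Lemma \ref{lem:grouplike}, and (c) by Proposition \ref{prop:invertible}. So the square is cartesian.
\end{proof}

In particular $\bW$ is the fibre of $\ind$, and each $\bB(C)$ is equivalent to $\bW$.

\subsection{Proof of Theorem \ref{thm:group}}

\begin{proof}
Put $U_\bullet=\Map(N,\bB_\bullet)$. It maps to $\Map(N,S_\bullet)=S_\bullet\Loc(N)$.

We first identify $\pi_1\|U_\bullet\|$. Since $U_0=*$, this group has generators $\pi_0U_1$ and relations $\pi_0U_2$. The generators are the concordance classes of unobstructed branes over $N$. By \eqref{eq:segal}, every element of $\pi_0U_2$ is represented by two such branes $F',F''$ and an extension of $F''_+$ by $F'_+$. We may translate $F''$ above $F'$. By Lemma \ref{lem:hom}, the element then comes from a stacked extension, by applying $\mathrm{sc}$. The generators commute by Lemma \ref{lem:slide}. So Proposition \ref{prop:presentation} gives $\pi_1\|U_\bullet\|=\Gun(T^*N)$.

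Let $P$ be the fibre product in the statement. The natural map $\|U_\bullet\|\to\Map(N,\|\bB_\bullet\|)$ induces a loop map $\Omega\|U_\bullet\|\to P$ over $K(\Loc N)$. We show that it is an equivalence.

Let $I\subset K_0(\Loc N)$ be the subgroup of classes whose image in $K^0(N)$ lies in $\ind[N,\bL]$. Let $\mathcal D\subset\Loc(N)$ be the stable subcategory of objects with class in $I$. By Theorem \ref{thm:square}, these are exactly the maps $N\to\Perf^\simeq$ which lift to $\bB$. By the cofinality theorem \cite[1.10.1]{TT90}, $K(\mathcal D)$ is the union of the components of $K(\Loc N)$ indexed by $I$. Both $\Omega\|U_\bullet\|$ and $P$ lie over these components, and each of them contains an object $E$ of $\mathcal D$. So it suffices to compare the fibres over such an object.

The map $U_\bullet\to S_\bullet\mathcal D$ satisfies the hypotheses of Lemma \ref{lem:fibration}. Indeed, (a) follows from \eqref{eq:segal} and (b) from the definition of $\mathcal D$. Condition (c) follows from Proposition \ref{prop:invertible}, because a fibrewise equivalence over $N$ induces an equivalence on spaces of sections. Hence the first of the maps
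\[
\Map(N,\bB)\longrightarrow\Omega\|U_\bullet\|\longrightarrow P
\]
is an equivalence on fibres over $E$. By Theorem \ref{thm:square}, so is the composite. Therefore so is the second map.

The exact sequence is the Mayer--Vietoris sequence of $P$.
\end{proof}

The fibre of $P\to K(\Loc N)$ is $\Map(N,\bW)$. So we also have an exact sequence
\begin{equation}\label{eq:W}
K_1(\Loc N)\xrightarrow{\ \partial\ }[N,\bW]\longrightarrow\Gun(T^*N)\xrightarrow{\ \Theta\ }K_0(\Loc N).
\end{equation}

\section{The Biran--Cornea map}\label{sec:theta}

A local system $\ell$ of permitted rank $r$ gives the unobstructed brane $\ell\boxtimes k_{(0,\infty)}$ on the zero section. This defines a map $z_r:BGL_r(k)\to\bB\to\bL$. By Theorem \ref{thm:square}, $\ind\circ z_r$ is the standard map $BGL_r(k)\to K(k)$.

\subsection{Local systems of arbitrary rank}

\begin{proof}[Proof of Corollary \ref{cor:allranks}]
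Local systems generate $K_0(\Loc N)$, so $\Theta$ is surjective. By Theorem \ref{thm:group}, it remains to show that $\Gimm_1(T^*N)\to K^{-1}(N)$ is onto. In other words, we must lift every based map $f:\Sigma N_+\to K(k)$ to $\bL$.

The map $f$ lands in the identity component $BGL(k)^+$. Since this component is a loop space, it is a retract of $\Omega\Sigma BGL(k)^+\simeq\Omega\Sigma BGL(k)$. So $f$ lifts to $\Omega\Sigma BGL(k)$, and by compactness to some $\Omega\Sigma BGL_r(k)$. Translate $z_r$ so that it preserves base points, and extend it to a loop map $\Omega\Sigma BGL_r(k)\to\bL$. Since $\ind$ is a loop map, this extension lifts the standard map $\Omega\Sigma BGL_r(k)\to K(k)$. So $f$ lifts to $\bL$.
\end{proof}

\subsection{Local systems of rank one}

We now work in rank one. Proposition \ref{prop:thom}, applied to spheres, gives $\pi_n\bL=\pi_n\M$.

Let $a_1,\dots,a_n\in k^*$. Let $\ell_i$ be the local system on the torus $T^n$ with holonomy $a_i$ along the $i$-th circle and trivial holonomy along the others. The class
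\[
\sum_{J\subset\{1,\dots,n\}}(-1)^{n-|J|}\,z_1\Big(\bigotimes_{i\in J}\ell_i\Big)\in[T^n,\bL]
\]
vanishes on every proper coordinate subtorus. Since $\Sigma T^n$ splits as a wedge of spheres, it is pulled back from a unique element $\langle a_1,\dots,a_n\rangle\in\pi_n\bL$. Its index is the product of the classes $[\ell_i]-1$. Therefore
\begin{equation}\label{eq:symbols}
h\langle a_1,\dots,a_n\rangle=a_1\wedge\dots\wedge a_n,\qquad\ind\langle a_1,\dots,a_n\rangle=\pm\{a_1,\dots,a_n\}\in K_n(k).
\end{equation}
By Lemma \ref{lem:thom}, for $n\leqslant4$ the map $\pi_n(\ind)\otimes\Q$ is, up to sign, the symbol map $\bigwedge^nk^*_\Q\to K_n(k)_\Q$.

\begin{lemma}\label{lem:W}
The space $\bW$ is simply connected. If $k=\F_2$, then $\pi_2\bW=0$. If $k$ is infinite, there is an exact sequence
\[
0\to\mathrm{Bl}(k)_\Q\to\pi_2\bW\otimes\Q\xrightarrow{\ h\ }\textstyle\bigwedge^2k^*_\Q\to K_2(k)_\Q\to0 .
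\]
\end{lemma}

\begin{proof}
On $\pi_0$, the index is a surjection $\Z\to\Z$. The homomorphism $k^*\to\pi_1\bL$, $a\mapsto\langle a\rangle$, is split injective by \eqref{eq:symbols}, and it lifts the projection $k^*\to A$. By Lemma \ref{lem:thom}(i) it is bijective. So $\pi_1(\ind)$ is bijective. The map $\pi_2(\ind)$ is onto, since symbols generate $K_2$ of a field. Hence $\bW$ is simply connected, and we have an exact sequence
\[
\pi_3\bL\to K_3(k)\to\pi_2\bW\to\pi_2\bL\to K_2(k)\to0 .
\]
For infinite $k$, the quotient of $K_3(k)_\Q$ by the symbols is $\mathrm{Bl}(k)_\Q$, by Suslin's theorem \cite{Su91}. This gives the last claim.

Let $k=\F_2$. The identity components of $\bL$ and $K(\F_2)$ are $2$-connected, and $K_3(\F_2)=H_3(GL(\F_2))=\Z/3$. We must show that $\pi_3(\ind)\neq0$. Let $Y$ be the lens space $S^3/(\Z/3)$. For a generic function $f$ on $S^3$, the direct image of $k_{\{t>f\}}$ is an unobstructed brane of rank one over $Y$. Its local system at infinity is the regular representation $\F_2\oplus\F_4$ of $\Z/3=\F_4^*$. After subtracting a constant, its class in $[Y,\bL]$ factors through $S^3$. The index of the resulting element of $\pi_3\bL$ is the image of a generator under $H_3(\F_4^*)\to H_3(GL(\F_2))$. This is nonzero by Quillen's computation \cite{Qu72}.
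\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rankone}]
Suppose first that $n\leqslant2$. The fibres of $\bB\to\Perf^\simeq$ are simply connected, so every map $N\to\Perf^\simeq$ lifts to $\bB$. Thus every object of $\Loc(N)$ has the form $F_+$, and $\Theta$ is onto.

(i) In both cases $[N,\bW]=0$ by Lemma \ref{lem:W}. We conclude by \eqref{eq:W}.

(ii) Here $[N,\bW]=\pi_2\bW$. The category $\Loc(N)$ has a bounded $t$-structure whose heart consists of the finite-dimensional representations of $\pi_1N$. By the theorem of the heart \cite{Ba15}, d\'evissage and Schur's lemma, $K_1(\Loc N)$ is generated by scalar automorphisms of simple local systems $E$. Write $E=F_+$. The same scalar is an automorphism of $F$, so it lifts to a loop in $\Map(N,\bB)$. Hence $\partial=0$ in \eqref{eq:W}, and $\ker\Theta=\pi_2\bW$. Lemma \ref{lem:W} gives the exact sequence. Finally, $h$ is rationally injective on $\pi_2\bL$ and factors through $\Gimm(T^*N)$. So the kernel of $h$ on $\pi_2\bW\otimes\Q$ is the kernel of the forgetful map.

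(iii) Let $p_3,\dots,p_n$ be distinct primes greater than $3$, and put $\xi=\langle3,-2,p_3,\dots,p_n\rangle$. The Steinberg relation gives $\ind\xi=0$, so $\xi$ lifts to $\pi_n\bW$. Pull the lift back along a map $N\to S^n$ of degree one. We obtain an unobstructed brane with $F_+=0$ on which $h$ is nonzero.

(iv) Let $\beta\in H^3(BGL(\C)^+;\R)$ be the Borel class. It is primitive and vanishes on $GL_1(\C)$. On $SL_2(\C)$ it is a nonzero multiple of the volume class \cite{Du01}. Let $\bL^\circ$ be the identity component of $\bL$. By the Milnor--Moore theorem, $H_3(\bL^\circ;\Q)$ is spanned by spherical classes and by products of classes of positive degree. The class $\ind^*\beta$ vanishes on the products, because it is primitive. The spherical classes are spanned by the $\langle a_1,a_2,a_3\rangle$, which are built from local systems of rank one. So $\ind^*\beta=0$.

Let $E$ be the local system given by a lift of the holonomy. If $[E]$ were in the image of $\Theta$, the map $N\to BGL(\C)^+$ defined by $E$ would lift to $\bL^\circ$, by Theorem \ref{thm:group}. The volume of $N$ would then be zero, which is absurd.
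\end{proof}

\subsection{The four-torus}

This subsection is independent of the previous ones. Let $\mathbb K$ be the Novikov field over $\C$ in the variable $q$, and let $E=\mathbb K^*/q^\Z$ be the Tate curve. Write $T^4=T^2\times T^2$, with factors of area one, and let $\Gamma$ be a product of two meridians. For $x,y\in\mathbb K$ of valuation zero, let $\Gamma_{x,y}$ be this torus with the local system of holonomy $(x,y)$.

We use homological mirror symmetry in the following form \cite{AS10,Ab21}. The split closure of $\DFuk(T^4)$ is equivalent to $D^b\mathrm{Coh}(E\times E)$, and $\Gamma_{x,y}$ corresponds to the skyscraper sheaf at $(x,y)$. Passing to the split closure is injective on $K_0$ \cite{Th97}.

\begin{proof}[Proof of Proposition \ref{prop:torus}]
We use the classical rational equivalences carried by a hyperelliptic curve. Consider the principally polarized abelian surface and the theta function
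\[
J=(\mathbb K^*)^2/\langle(q^2,q),(q,q^2)\rangle,\qquad\theta(x,y)=\sum_{i,j\in\Z}q^{i^2+ij+j^2}x^iy^j .
\]
The divisor $\{\theta=0\}$ is a symmetric theta divisor, so its quotient by $\pm1$ is a connected curve with rational components. Hence the zero-cycle class of $[P]+[-P]$ is the same for all points $P$ of the divisor.

We have $\theta(q^{-1}a,q^{-1}y)=1+a+y+O(q)$. For $a=1,2$, Hensel's lemma gives a root $y_a\in\C[[q]]$ with constant term $-1-a$. Push the two resulting cycles forward along the isogeny $J\to E\times E$. We obtain
\begin{equation}\label{eq:relation}
[\Gamma_{2,y_2}]+[\Gamma_{1/2,1/y_2}]=[\Gamma_{1,y_1}]+[\Gamma_{1,1/y_1}]\quad\text{in }K_0(\DFuk(T^4)).
\end{equation}

Taking constant terms turns a rank one unitary local system into a map to $B\C^*$, where $\C^*$ is discrete. As in \eqref{eq:h}, the image of the fundamental class in $\bigwedge^2\C^*_\Q$ is an invariant of oriented cobordism. On the left side of \eqref{eq:relation} it is twice $2\wedge3$, which is nonzero. On the right side it vanishes.
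\end{proof}

\end{document}
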